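\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{que}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\check H}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\chr}{char}

\title{\v Cech Cohomology of Boundaries of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which abelian groups occur as the top \v Cech cohomology of the Gromov boundary of a hyperbolic group. In each dimension $n\ge2$ they are exactly the nonzero finitely presented modules over finitely presented groups. Up to a stabilization, they are exactly the recursively presented abelian groups. We also determine the possible sets of characteristics in which a boundary attains its dimension. In particular, some torsion-free hyperbolic group has cohomological dimension $3$ over $\Q$ and $2$ over every finite field. Finally, we construct hyperbolic duality groups whose dualizing modules are not free abelian.
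\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two questions guide the topological study of word hyperbolic groups:
\begin{enumerate}
\item which compacta are Gromov boundaries, and
\item which groups share a given boundary?
\end{enumerate}
The first of them heads the problem list \cite{KapP}. Here we answer it at the level of top-dimensional \v Cech cohomology.

Question (1) reduces to connected boundaries \cite{Swi16}, and every boundary is a Markov compactum \cite{Paw}. In dimension $1$ there are explicit answers. A connected boundary of dimension $1$ without local cutpoints is the Sierpi\'nski curve or the Menger curve \cite{KK}. Hoda and \'Swi\k atkowski \cite{HS} characterized the groups whose boundaries are trees of graphs, and described these boundaries by finite data.

In higher dimensions, even the cohomology groups that can occur have not been described. By a theorem of Bestvina and Mess \cite{BM}, $\cH^k(\partial G)\cong H^{k+1}(G;\Z G)$ for $k\ge1$. A connected boundary is locally connected \cite{BM,Swa}, so its first cohomology is free abelian. Torsion may appear from degree $2$ on \cite{BM,Dra99}. However, for Coxeter groups the formula of Davis \cite{Dav98} shows that these groups are direct sums of cyclic groups, and the same holds in all earlier computations known to us. Our first result shows that the general picture is very different. Throughout, a module over a group $Q$ is a right $\Z Q$-module.

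\begin{mainthm}\label{A}
Let $n\ge2$ and let $M$ be an abelian group. The following are equivalent:
\begin{enumerate}
\item $M\cong\cH^n(\partial G)$ for some hyperbolic group $G$ with $\dim\partial G=n$;
\item the same holds with $G$ torsion-free and $1$-ended;
\item $M$ is the additive group of a nonzero finitely presented module over a finitely presented group.
\end{enumerate}
\end{mainthm}

In fact the module structure is realized too (Theorem~\ref{thm:real}), so this is a Rips construction for the top cohomology of a group.

Condition (3) can be made intrinsic after a stabilization. Write $A^{(\infty)}$ for the direct sum of countably many copies of $A$, and call $A^{(\infty)}\oplus\Z^{(\infty)}$ the \emph{stabilization} of $A$. An abelian group is \emph{stable} if it is isomorphic to its stabilization. It is \emph{recursively presented} if it has a presentation with generators indexed by $\Z$ and a recursively enumerable set of relations.

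\begin{mainthm}\label{B}
Let $n\ge2$ and let $B$ be a stable abelian group. The following are equivalent:
\begin{enumerate}
\item $B\cong\cH^n(\partial G)$ for some hyperbolic group $G$;
\item the same holds with $G$ torsion-free and $1$-ended, and with $\dim\partial G=n$;
\item $B$ is recursively presented.
\end{enumerate}
\end{mainthm}

Thus computability is the only stable restriction on a cohomology group of a boundary in any degree $n\ge2$.

Next we consider dimension theory. For a field $\K$, the cohomological dimension $\dim_\K\partial G$ depends only on the characteristic of $\K$. Put
\[
\Pi(G)=\{\chr\K : \dim_\K\partial G=\dim\partial G\}.
\]
For torsion-free $G$ this is the set of characteristics in which $\cd_\K G=\cd G$, and it is known to be nonempty \cite{DL}. The examples of \cite{BM,Dra99} show that it need not contain $0$. For Coxeter groups, Davis's formula shows that it contains all primes as soon as it contains $0$.

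\begin{mainthm}\label{C}
Let $n\ge2$ and let $\Pi\subset\{0\}\cup\{\text{primes}\}$. The following are equivalent:
\begin{enumerate}
\item $\Pi=\Pi(G)$ for some hyperbolic group $G$ with $\dim\partial G=n$;
\item the same holds with $G$ torsion-free and $1$-ended;
\item either $\Pi$ is a finite nonempty set of primes, or $0\in\Pi$ and the set of primes outside $\Pi$ is recursively enumerable.
\end{enumerate}
\end{mainthm}

We know of no earlier example of a group of type FP with $\cd_{\F_p}<\cd_\Q$.

Our last result concerns duality groups in the sense of Bieri and Eckmann \cite{BE}. A group $G$ of type FP is a \emph{duality group} of dimension $d$ if $H^i(G;\Z G)=0$ for $i\ne d$ and the \emph{dualizing module} $H^d(G;\Z G)$ is torsion-free. Whether this module must be free abelian is an old question (for background see \cite{Bie,Bro}). To our knowledge the following are the first counterexamples.

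\begin{mainthm}\label{D}
For every $m\ge2$ there is a torsion-free hyperbolic duality group of dimension $3$ whose dualizing module, as an abelian group, has $\Z[1/m]$ as a direct summand.
\end{mainthm}

The proof of Theorem~\ref{A} encodes a presentation of a module in a graph of hyperbolic manifolds, a higher-dimensional analogue of the graphs of surfaces in \cite{HS}. We then pass to a quotient in the manner of Rips \cite{Rip}, Ol'shanskii \cite{Ols} and Belegradek--Osin \cite{BO}. The control of cohomology under such quotients is due to Sun and Petrosyan \cite{Sun,PS}; Fournier-Facio and Sauer \cite{FFS} use it to retain the top cohomology of a closed manifold. Theorem~\ref{B} rests on Higman's embedding theorem, and is analogous to the results of Baumslag, Dyer and Miller \cite{BDM} on the homology of finitely presented groups. Theorem~\ref{D} uses the reflection trick of Davis \cite{Dav08}.

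\subsection{Examples.}
The following groups $G_i$ are torsion-free, $1$-ended and hyperbolic, with $2$-dimensional boundary.

Apply Theorem~\ref{A} to the module $\Z[1/2]$ over $\langle t\rangle\cong\Z$, which has one generator $x$ and one relation $xt-x-x$. This gives a group $G_1$ whose boundary has the same second cohomology as the suspension of the dyadic solenoid. Here $\cd_\Q G_1=3$ and $\cd_{\F_2}G_1=2$.

Apply Theorem~\ref{B} to the stabilization of $\Q\oplus\Q/\Z$. This gives a single group $G_2$ such that every countable abelian group embeds in $\cH^2(\partial G_2)$.

Apply Theorem~\ref{C} to $\Pi=\{0\}$. This gives a group $G_3$ with $\cd_\Q G_3=3$ and $\cd_{\F_p}G_3=2$ for \emph{every} prime $p$. For $G_1$ and $G_3$, the dimension over $\F_p$ cannot be smaller than $2$, because these groups are $1$-ended.

\subsection{Organization of the paper.}
Section~\ref{s:prelim} recalls the results that we quote. Section~\ref{s:nec} proves the implications (1)$\Rightarrow$(3) in Theorems \ref{A}, \ref{B} and \ref{C}; the implications (2)$\Rightarrow$(1) are trivial. Sections \ref{s:graphs} and \ref{s:quot} complete the proof of Theorem~\ref{A}. Section~\ref{s:modules} constructs the modules needed for Theorems \ref{B} and \ref{C}, whose proofs are completed in Section~\ref{s:BC}. Section~\ref{s:duality} proves Theorem~\ref{D} and is independent of Sections \ref{s:nec}--\ref{s:BC}. Section~\ref{s:final} contains some closing comments.

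\section{Boundaries, manifolds and Dehn fillings}\label{s:prelim}

\subsection{Cohomology of the boundary}
Cohomology has integer coefficients unless stated otherwise, and $H^*_c$ denotes cohomology with compact supports.

\begin{thm}[\cite{BM}; see also \cite{Dra06}]\label{thm:BM}
Let $G$ be an infinite hyperbolic group, let $X$ be a contractible Rips complex of $G$, and let $R$ be $\Z$ or a field.
\begin{enumerate}
\item For $k\ge1$ there are $G$-equivariant isomorphisms $\cH^k(\partial G;R)\cong H^{k+1}_c(X;R)\cong H^{k+1}(G;RG)$.
\item $\dim_R\partial G$ is the largest $k$ with $\cH^k(\partial G;R)\ne0$, and $\dim_\Z\partial G=\dim\partial G$.
\item If $G$ is torsion-free, then $\cd_RG=\dim_R\partial G+1$.
\end{enumerate}
\end{thm}

If $\dim\partial G=n$, then $\cH^n(\partial G;\K)\cong\cH^n(\partial G)\otimes\K$ by the universal coefficient theorem. Hence
\begin{equation}\label{eq:Pi}
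\Pi(G)=\{\chr\K:\cH^n(\partial G)\otimes\K\ne0\}.
\end{equation}

\subsection{Hyperbolic manifolds with geodesic boundary}

\begin{fact}[\cite{Mil,Lub}]\label{fact:Mil}
For every $d\ge3$ there is a closed connected oriented hyperbolic $d$-manifold $Y$ containing two disjoint closed connected oriented embedded totally geodesic hypersurfaces $\Sigma,\Sigma'$ such that $Y\setminus(\Sigma\cup\Sigma')$ is connected.
\end{fact}

\begin{lem}\label{lem:blocks}
Let $\Sigma$ be as above. For every $k\ge1$ there is a compact connected oriented hyperbolic $d$-manifold $B_k$ whose boundary is totally geodesic and consists of $k$ copies of $\Sigma$ and $k$ copies of $\Sigma$ with the opposite orientation.
\end{lem}

\begin{proof}
Let $B_1$ be $Y$ cut along $\Sigma$. The intersection number with $\Sigma'$ is an epimorphism $\pi_1B_1\to\Z$ which vanishes on all loops in $\partial B_1$. Let $B_k$ be the associated $k$-fold cyclic cover.
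\end{proof}

\subsection{Dehn fillings}
The next statement is a variant of a theorem of I.~Kapovich \cite{Kap99}; for this form see \cite[Section 2.1]{FF}.

\begin{thm}\label{thm:mal}
Let $G$ be a torsion-free hyperbolic group, let $H\le G$ be a non-cyclic subgroup, and let $c\in G\setminus\{1\}$ be an element which is not a proper power. Then there are $a,b\in H$ such that $c,a,b$ is a basis of a free, malnormal, quasiconvex subgroup of $G$.
\end{thm}

A torsion-free hyperbolic group is hyperbolic relative to any malnormal quasiconvex subgroup \cite[Theorem 7.11]{Bow}. Conversely, a group which is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Osi06}. In the next theorem, (1) is due to Osin \cite{Osi07} (see also \cite{GrM}), and (2) is due to Petrosyan and Sun \cite[Theorem A]{PS}.

\begin{thm}\label{thm:fill}
Let $G$ be a torsion-free hyperbolic group, let $P\le G$ be malnormal and quasiconvex, and let $E\subset G\setminus\{1\}$ be finite. There is a finite set $E'\subset P\setminus\{1\}$ such that for each $K\lhd P$ disjoint from $E'$, the groups $\bar P=P/K$ and $\bar G=G/\ncl K$ have the following properties:
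\begin{enumerate}
\item $\bar P$ embeds in $\bar G$, the group $\bar G$ is hyperbolic relative to $\bar P$, and no element of $E$ becomes trivial in $\bar G$;
\item for every $\bar G$-module $A$, the natural map $H^*(\bar G,\bar P;A)\to H^*(G,P;A)$ is an isomorphism.
\end{enumerate}
\end{thm}

\section{Necessary conditions}\label{s:nec}

The implications (1)$\Rightarrow$(3) in Theorems \ref{A}, \ref{B} and \ref{C} are the three parts of the following proposition.

\begin{prop}\label{prop:nec}
Let $G$ be a hyperbolic group and let $n\ge2$.
\begin{enumerate}
\item If $\dim\partial G=n$, then $\cH^n(\partial G)$ is a nonzero finitely presented $G$-module.
\item The abelian group $\cH^n(\partial G)$ is recursively presented.
\item If $\dim\partial G=n$, then $\Pi(G)$ satisfies condition (3) of Theorem~\ref{C}.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C^*$ be the complex of finitely supported cochains on the barycentric subdivision of a contractible Rips complex, and let $Z^k\subset C^k$ be the cocycles. Put $M=\cH^n(\partial G)\cong H^{n+1}(C^*)$.

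(1) By Theorem~\ref{thm:BM}, $M\ne0$, and the sequence
\[
0\to Z^{n+1}\to C^{n+1}\to C^{n+2}\to\cdots
\]
is exact; it has finite length. Each $C^k$ is a finite sum of modules $\Z[F\backslash G]$ with $F$ finite, so it is of type $\mathrm{FP}_\infty$. The kernel of an epimorphism between modules of type $\mathrm{FP}_\infty$ is again of this type \cite[Proposition 1.4]{Bie}. By descending induction, $Z^{n+1}$ is finitely presented. Its quotient $M$ by the finitely generated image of $C^n$ is then finitely presented as well.

(2) The word problem in $G$ is solvable, so we can list the elements of each $C^k$ and compute sums and coboundaries. Take the elements of $Z^{n+1}$ as generators of $M$. As relations take the addition table of $Z^{n+1}$ and all coboundaries. This set of relations is recursively enumerable.

(3) We use \eqref{eq:Pi}. Suppose $M\otimes\Q=0$. The finitely many generators of the module $M$ have finite order, so $M$ has finite exponent $e>1$. Then $\Pi(G)$ is the set of prime divisors of $e$.

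Suppose $M\otimes\Q\ne0$, so that $0\in\Pi(G)$. A prime $p$ lies outside $\Pi(G)$ if and only if each generator of the module $M$ lies in $pM$. If this holds, it is witnessed by finitely many identities in a free $\Z G$-module, and such identities can be listed and checked. So these primes form a recursively enumerable set.
\end{proof}

\section{The graph of manifolds associated to a module}\label{s:graphs}

Fix $d\ge3$, a finitely presented group $Q$, and a finitely presented $Q$-module $M$ with generators $x_1,\dots,x_r$, where $r\ge1$. Write the relations of $M$ as nonempty formal sums
\[
\rho_j=\sum_{\alpha\in T_j}\varepsilon_\alpha\,x_{i(\alpha)}\,q_\alpha,\qquad \varepsilon_\alpha=\pm1,\quad q_\alpha\in Q,
\]
where the sets $T_j$ of \emph{terms} are finite and pairwise disjoint. Add to the list the negative of each relation, and then the trivial relation $\rho_0=\sum_i(x_i-x_i)$. This does not change $M$. Now each $x_i$ occurs in $k_i\ge1$ terms with sign $+1$ and in $k_i$ terms with sign $-1$.

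\subsection{The complex $Z$ and its cover $Z_Q$}
For each generator $x_i$ take a copy $B^i$ of the manifold $B_{k_i}$ from Lemma~\ref{lem:blocks}, and call it a \emph{block}. Label the components of $\partial B^i$ bijectively by the terms $\alpha$ with $i(\alpha)=i$, so that the component $\partial_\alpha$ is a copy of $\varepsilon_\alpha\Sigma$. For each relation $\rho_j$ take a copy $\Sigma_j$ of $\Sigma$. For each $\alpha\in T_j$, glue $\partial_\alpha$ to $\Sigma_j$ by the identity of $\Sigma$. Finally, at a point $z\in\Sigma_0$ attach one circle for each element $u$ of a finite generating set of $Q$. Call the resulting finite $d$-dimensional complex $Z$.

Every block meets $\Sigma_0$ and every $\Sigma_j$ meets a block, so $Z$ is connected. Locally it is obtained by gluing hyperbolic half-spaces along their boundary hyperplanes and attaching arcs at a point. It is therefore locally CAT$(-1)$ \cite[Chapter II.11]{BH}. Hence $Z$ is aspherical and $\Gamma=\pi_1Z$ is torsion-free and hyperbolic. The groups $V_i=\pi_1B^i$ are vertex groups of the evident splitting of $\Gamma$. We view them as subgroups of $\Gamma$; they are finitely generated and not cyclic.

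Define a cover $Z_Q\to Z$ as follows. Take copies $B^i\times\{q\}$ and $\Sigma_j\times\{q\}$ for all $q\in Q$. For $\alpha\in T_j$, glue the component $\partial_\alpha$ of $B^{i(\alpha)}\times\{q_\alpha q\}$ to $\Sigma_j\times\{q\}$. Over the circle labelled $u$, place an edge from $(z,q)$ to $(z,uq)$ for each $q$. These edges make $Z_Q$ connected. The group $Q$ acts on $Z_Q$ by right multiplication, freely and with quotient $Z$. We get an epimorphism
\[
\varphi\colon\Gamma\to Q .
\]
Since the blocks lift homeomorphically to $Z_Q$, each $V_i$ lies in $\ker\varphi$.

\subsection{Top cohomology of intermediate covers}

\begin{prop}\label{prop:top}
Suppose that $\varphi$ factors as a composition of epimorphisms $\Gamma\to G\to Q$, and that each $V_i$ maps onto $N=\ker(G\to Q)$. Then $H^d(\Gamma;\Z G)\cong M$ as $G$-modules, where $G$ acts on $M$ through $Q$.
\end{prop}

\begin{proof}
Let $Z_G\to Z$ be the regular cover with group $G$. As $Z$ is a finite aspherical complex, $H^d(\Gamma;\Z G)=H^d_c(Z_G)$. Let $O\subset Z_G$ be the preimage of the interiors of the blocks, and let $C$ be its complement. Since $\dim C=d-1$, we have an exact sequence
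\[
H^{d-1}_c(C)\longrightarrow H^d_c(O)\longrightarrow H^d_c(Z_G)\longrightarrow0 .
\]
The set $O$ is an oriented $d$-manifold, so $H^d_c(O)$ is free abelian on the components of $O$. The map $Z_G\to Z_Q$ is a regular cover with group $N$. As $V_i$ maps onto $N$, the preimage of the interior of each $B^i\times\{q\}$ is connected; denote the corresponding basis element by $x_iq$. Thus $H^d_c(O)$ is the free $Q$-module on $x_1,\dots,x_r$.

Since $d-1\ge2$, the lifts of the circles do not contribute to $H^{d-1}_c(C)$. So this group is free abelian on the components of the preimages of the $\Sigma_j$. Consider a component lying over $\Sigma_j\times\{q\}$. For each $\alpha\in T_j$, exactly one sheet of $O$ is attached to it. This sheet lies over $B^{i(\alpha)}\times\{q_\alpha q\}$ and induces $\varepsilon_\alpha$ times the orientation of $\Sigma$. So, up to a global sign, the connecting homomorphism sends this component to
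\[
\sum_{\alpha\in T_j}\varepsilon_\alpha x_{i(\alpha)}q_\alpha q=\rho_jq .
\]
Every pair $(j,q)$ occurs, so the cokernel is $M$.
\end{proof}

\section{Quotients and the proof of Theorem \ref{A}}\label{s:quot}

We now find a hyperbolic group $G$ as in Proposition~\ref{prop:top} whose cohomology in high degrees is that of $\Gamma$. We impose one relation at a time.

\begin{lem}\label{lem:step}
Let $G$ be a torsion-free hyperbolic group, let $H_1,\dots,H_r$ be non-cyclic subgroups, let $H$ be one of them, and let $g\in G$. There is $h\in H$ such that the group $\bar G=G/\ncl{gh}$ has the following properties:
\begin{enumerate}
\item $\bar G$ is torsion-free and hyperbolic;
\item the images of $H_1,\dots,H_r$ in $\bar G$ are not cyclic;
\item the map $H^k(\bar G;A)\to H^k(G;A)$ is an isomorphism for all $k\ge3$ and all $\bar G$-modules $A$.
\end{enumerate}
\end{lem}

\begin{proof}
If $g=1$, take $h=1$. Otherwise write $g=c^e$, where $e\ge1$ and $c$ is not a proper power. Theorem~\ref{thm:mal} gives $a,b\in H$ such that $P=\langle c,a,b\rangle$ is free of rank $3$, malnormal and quasiconvex. Abelian subgroups of $G$ are cyclic, so each $H_i$ contains a nontrivial commutator. Let $E$ consist of one such commutator for each $i$, and let $E'$ be given by Theorem~\ref{thm:fill}. Put
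\[
h=ab\,ab^2\cdots ab^l .
\]
For large $l$, the word $c^eh$ satisfies the small cancellation condition $C'(1/6)$ and is not a proper power. By Greendlinger's lemma, for large $l$ its normal closure $K$ in $P$ is disjoint from $E'$. The group $\bar P=\langle c,a,b\mid c^eh\rangle$ is hyperbolic, and its presentation complex is aspherical \cite{LS}. By Theorem~\ref{thm:fill}(1), $\bar G$ is hyperbolic and (2) holds.

Choose a classifying space $BG$ containing a rose $BP$ as a subcomplex. Attach a $2$-cell along the word $c^eh$. This turns $BP$ into $B\bar P$, and it turns $BG$ into a complex $T$ with $\pi_1T=\bar G$. By excision, $H^*(T,B\bar P;A)=H^*(G,P;A)$. By Theorem~\ref{thm:fill}(2) and the five lemma, the classifying map $T\to B\bar G$ induces an isomorphism $H^*(\bar G;A)\to H^*(T;A)$. As $T$ differs from $BG$ by a single $2$-cell, (3) follows. In particular $\cd\bar G<\infty$, so $\bar G$ is torsion-free.
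\end{proof}

\begin{thm}\label{thm:real}
Let $d\ge3$, let $Q$ be a finitely presented group, and let $M$ be a nonzero finitely presented $Q$-module. There are a torsion-free $1$-ended hyperbolic group $G$ with $\cd G=d$ and an epimorphism $G\to Q$ with finitely generated kernel, such that $H^d(G;\Z G)\cong M$ as $G$-modules.
\end{thm}

\begin{proof}
Replace $Q$ by $Q\times\Z$, with the factor $\Z$ acting trivially on $M$. The module remains finitely presented, and the conclusion for $Q\times\Z$ implies the conclusion for $Q$. So we may assume that $Q$ is infinite.

Let $\Gamma$, $V_i$ and $\varphi$ be as in Section~\ref{s:graphs}, and put $K=\ker\varphi$. Fix a finite symmetric generating set $S$ of $\Gamma$ and a finite generating set $S_1$ of $V_1$. Since $Q$ is finitely presented, $K$ is the normal closure of a finite set $S_K$. Consider the following finite list of pairs $(g,V)$:
\[
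(svs^{-1},V_1)\ \ \text{for } s\in S,\ v\in S_1;\qquad
(k,V_1)\ \ \text{for } k\in S_K;\qquad
(v,V_i)\ \ \text{for } v\in S_1,\ i\ge2 .
\]
Starting from $\Gamma$, apply Lemma~\ref{lem:step} once for each pair, to the images of $g$, of $V$, and of $V_1,\dots,V_r$ in the current quotient. Part (2) of the lemma allows the process to continue. We obtain a torsion-free hyperbolic quotient $G$ of $\Gamma$ in which, for each pair, the image of $g$ lies in the image of $V$. Moreover,
\begin{equation}\label{eq:infl}
H^k(G;A)\cong H^k(\Gamma;A)\quad\text{for all $k\ge3$ and all $G$-modules $A$,}
\end{equation}
naturally in $A$.

In each pair both $g$ and $V$ lie in $K$. So all the added relators lie in $K$, and $\varphi$ descends to an epimorphism $G\to Q$. Its kernel $N$ is the image of $K$. By the first family of pairs, the image of $V_1$ is normal in $G$. By the second, it equals $N$. By the third, the image of every $V_i$ equals $N$. Proposition~\ref{prop:top} and \eqref{eq:infl} now give
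\[
H^d(G;\Z G)\cong H^d(\Gamma;\Z G)\cong M\ne0 .
\]
Since $\dim Z=d$, \eqref{eq:infl} also gives $\cd G\le d$, so $\cd G=d$. Finally, $N$ is a finitely generated infinite normal subgroup of infinite index, so $G$ is $1$-ended.
\end{proof}

\begin{proof}[Proof of the implication (3)$\Rightarrow$(2) in Theorem \ref{A}]
Apply Theorem~\ref{thm:real} with $d=n+1$. By Theorem~\ref{thm:BM}, $\dim\partial G=n$ and $\cH^n(\partial G)\cong M$.
\end{proof}

\section{Finitely presented modules with prescribed additive group}\label{s:modules}

Higman's theorem lets us work with recursively presented groups.

\begin{lem}\label{lem:Hig}
Let $S$ be a finitely generated recursively presented group, and let $M$ be a finitely presented $S$-module. Then $M^{(\infty)}$ is the additive group of a finitely presented module over a finitely presented group.
\end{lem}

\begin{proof}
By \cite{Hig}, $S$ embeds in a finitely presented group $Q$. After replacing $Q$ by $Q\times\Z$, the index of $S$ is infinite. The $Q$-module $M\otimes_{\Z S}\Z Q$ has the same presentation as $M$. As an abelian group it is a direct sum of copies of $M$, one for each coset of $S$.
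\end{proof}

\begin{prop}\label{prop:module}
Let $A$ be a recursively presented abelian group, and put $V=A\oplus\bigoplus_{k\in\Z}\Z e_k$. There is a finitely generated recursively presented group $S$ and a finitely presented $S$-module whose additive group is $\Z\delta\oplus V$, and which is generated by $\delta$.
\end{prop}

\begin{proof}
Let $a_i$, $i\in\Z$, be the generators of a recursive presentation of $A$. Define three automorphisms of $V$, each equal to the identity on $A$. The first is the shift $e_k\mapsto e_{k+1}$. The second exchanges $e_0$ and $e_1$ and fixes the other $e_k$. The third, denoted $\theta$, is given by
\[
e_{2i}\mapsto e_{2i+1},\qquad e_{2i+1}\mapsto a_i-e_{2i}-e_{2i+1}.
\]
It has order $3$, and it cyclically permutes the three sets
\[
\Omega_0=\{e_{2i}\},\qquad\Omega_1=\{e_{2i+1}\},\qquad\Omega_2=\{a_i-e_{2i}-e_{2i+1}\}.
\]
Their union $\Omega$ generates $V$.

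Let $H$ be the free group of rank $3$, acting on $V$ on the right by these automorphisms. Any two elements of $\Omega$ are moved into $\Omega_0\cup\Omega_1=\{e_k\}$ by a single power of $\theta$. The first two automorphisms generate a group containing all finitely supported permutations of the $e_k$. Hence
\begin{equation}\label{eq:orbits}
\text{every pair in $\Omega\times\Omega$ lies in the $H$-orbit of $(e_0,e_0)$ or of $(e_0,e_1)$.}
\end{equation}

Put $S=H\ltimes V$. It is generated by $H$ and $e_0$. It has a recursively enumerable presentation on the basis of $H$ together with all $a_i$ and $e_k$. Each $a_i$ and $e_k$ is a computable word in $e_0$ and the basis of $H$. So $S$ is finitely generated and recursively presented.

Write the elements of the group ring $\Z V$ as sums of symbols $y^v$. The group $S$ acts on $\Z V$, with $V$ acting by multiplication and $H$ by ring automorphisms. This is the permutation module $\Z[H\backslash S]$. It is generated by $\delta=y^0$, and it is finitely presented because $H$ is finitely generated. Its submodules are the $H$-invariant ideals.

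The augmentation ideal $I$ is generated as an ideal by the elements $y^v-1$ with $v\in\Omega$. So $I^2$ is generated as an ideal by the products $(y^v-1)(y^w-1)$ with $v,w\in\Omega$. By \eqref{eq:orbits}, $I^2$ is generated as an $S$-module by the two elements
\[
(y^{e_0}-1)^2,\qquad(y^{e_0}-1)(y^{e_1}-1).
\]
Thus $\Z V/I^2$ is a finitely presented $S$-module. Its additive group is $\Z\delta\oplus I/I^2\cong\Z\delta\oplus V$.
\end{proof}

The summand $\Z\delta$ is visible in every characteristic. One more relation removes it in prescribed characteristics.

\begin{prop}\label{prop:primes}
Let $E$ be a recursively enumerable set of primes. There is a finitely presented module $M$ over a finitely presented group such that, for every field $\K$, we have $M\otimes\K=0$ if and only if $\chr\K\in E$.
\end{prop}

\begin{proof}
Let $R=\Z[1/p:p\in E]$. Choose a computable sequence $n_0,n_1,\dots$ in $E\cup\{1\}$ in which each element of $E$ occurs infinitely often. The additive group of $R$ has generators $b_0,b_1,\dots$ and relations $b_j=n_jb_{j+1}$, so it is recursively presented. Apply Proposition~\ref{prop:module} to $A=R$. We get a group $S$ and an $S$-module
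\[
M_0=\Z\delta\oplus Ru\oplus\bigoplus_k\Z e_k ,
\]
where $u$ denotes the element $1$ of $A=R$. Put $S'=S*\langle t\rangle$, and let $M_1$ be the quotient of $M_0\otimes_{\Z S}\Z S'$ by the relation $\delta=ut$. This is a finitely presented $S'$-module generated by $\delta$.

If $p\in E$, then $u\in pM_1$, so $\delta\in pM_1$ and $M_1=pM_1$. Hence $M_1\otimes\K=0$ when $\chr\K\in E$.

Suppose that $\chr\K\notin E$. Then $R\otimes\K\cong\K$, so $M_0\otimes\K$ is a vector space with basis $\delta,u,e_k$. Extend the action of $S$ on it to $S'$ by letting $t$ exchange $\delta$ and $u$ and fix each $e_k$. The map $M_0\to M_0\otimes\K$ then induces a nonzero homomorphism from $M_1$ to this vector space. So $M_1\otimes\K\ne0$.

Now apply Lemma~\ref{lem:Hig} to $M_1$.
\end{proof}

\section{Proofs of the remaining parts of Theorems \ref{B} and \ref{C}}\label{s:BC}

\begin{proof}[Proof of the implication (3)$\Rightarrow$(2) in Theorem \ref{B}]
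Apply Proposition~\ref{prop:module} to $A=B$, and then Lemma~\ref{lem:Hig}. We obtain a finitely presented module over a finitely presented group whose additive group is $B^{(\infty)}\oplus\Z^{(\infty)}\cong B$. Theorem~\ref{A} gives the required group $G$.
\end{proof}

\begin{proof}[Proof of the implication (3)$\Rightarrow$(2) in Theorem \ref{C}]
If $\Pi$ is a finite nonempty set of primes, let $M=\bigoplus_{p\in\Pi}\Z/p$, viewed as a module over the trivial group. Otherwise let $M$ be given by Proposition~\ref{prop:primes}, applied to the set of primes outside $\Pi$. In both cases $M\ne0$ and $\Pi=\{\chr\K:M\otimes\K\ne0\}$. The assertion follows from Theorem~\ref{A} and \eqref{eq:Pi}.
\end{proof}

\section{Duality groups and the proof of Theorem \ref{D}}\label{s:duality}

The quotients of Section~\ref{s:quot} give no control over cohomology in degree $2$. For Theorem~\ref{D} we use a reflection group with a noncompact chamber instead. Fix $m\ge2$.

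\subsection{The nerve}
Let $X_0$ be a triangulated regular neighbourhood in $\R^5$ of the presentation complex of $\langle a,t\mid tat^{-1}=a^m\rangle$. Let $X\to X_0$ be the infinite cyclic cover given by $a\mapsto0$, $t\mapsto1$. Let $\eta\colon X\to\R$ be a $\Z$-equivariant map; it is proper.

\begin{lem}\label{lem:X}
For every field $\K$, the map $\eta^*\colon H^i_c(\R;\K)\to H^i_c(X;\K)$ is an isomorphism for $i\le1$. Moreover, $H^2_c(X)\cong\Z[1/m]$.
\end{lem}

\begin{proof}
For a coefficient ring $R$, put $\Lambda=R[t^{\pm1}]$. The groups $H^*_c(X;R)$ are the cohomology groups of the presentation complex with coefficients in $\Lambda$. By Fox calculus, the cochain complex is the direct sum of $\Lambda\xrightarrow{t-1}\Lambda$ in degrees $0,1$, which is pulled back from the circle, and $\Lambda\xrightarrow{t-m}\Lambda$ in degrees $1,2$. Multiplication by $t-m$ is injective when $R$ is a field. When $R=\Z$, its cokernel is $\Z[1/m]$.
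\end{proof}

A simplicial complex is \emph{flag-no-square} if it is flag and has no induced cycle of length $4$. Every finite $2$-complex has a linear flag-no-square subdivision \cite{Dra99} (see also \cite{PrS}). Let $L_0$ be such a subdivision of the barycentric subdivision of the $2$-skeleton of $X_0$. Let $L$ be its lift to the $2$-skeleton $X^{(2)}$. As a cover of $L_0$, it is again flag-no-square. For a simplex $\sigma$ of $L$, possibly empty, let $L-\sigma$ be the full subcomplex spanned by the vertices outside $\sigma$.

\begin{lem}\label{lem:L}
For every $\sigma$ and every field $\K$, the map $\eta^*\colon H^i_c(\R;\K)\to H^i_c(L-\sigma;\K)$ is an isomorphism for $i\le1$. Moreover, $\Z[1/m]$ is a direct summand of $H^2_c(L)$.
\end{lem}

\begin{proof}
Passing to the $2$-skeleton does not change $H^0_c$ or $H^1_c$, so the case $\sigma=\emptyset$ follows from Lemma~\ref{lem:X}. The restriction $H^2_c(X)\to H^2_c(X^{(2)})$ is injective. Its cokernel embeds, by the coboundary map, in the free abelian group of finitely supported $3$-cochains on $X$. So the restriction splits, which proves the last assertion.

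Let $\sigma\ne\emptyset$. It lies in a simplex of the barycentric subdivision of $X^{(2)}$. So the simplices of $X$ whose interiors meet $\sigma$ form a chain; let $c$ be the smallest of them. Then $\sigma$ lies in the open star of $c$ in $X^{(2)}$. Choose a point $x\in\sigma$ in the interior of $c$. The closed star of $c$ is a cone with apex $x$, and $\sigma$ is star-shaped with respect to $x$.

Let $X_c$ be the subcomplex of $X$ formed by the simplices not containing $c$. Pushing radially away from $x$ gives a deformation retraction of $|L|\setminus\sigma$ onto $X_c^{(2)}$. The space $|L|\setminus\sigma$ also deformation retracts onto $L-\sigma$. Both deformations are stationary outside a bounded set. So $L-\sigma$ and $X_c^{(2)}$ are properly homotopy equivalent by maps equal to the identity outside a compact set. Such maps commute with $\eta$ up to proper homotopy. It therefore suffices to show that $H^i_c(X;\K)\to H^i_c(X_c;\K)$ is an isomorphism for $i\le1$.

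The group $H^i_c(X,X_c;\K)$ is the reduced cohomology of the link of $c$ in degree $i-\dim c-1$. Since $X$ is a $5$-manifold with boundary, this link is a sphere or a ball of dimension $4-\dim c$. So the relative group vanishes for $i\le4$, which is more than we need.
\end{proof}

\subsection{The group}
Let $W$ be the right-angled Coxeter group with nerve $L$. Its generating set $S$ is the infinite vertex set of $L$. For $T\subset S$, let $W_T$ be the subgroup generated by $T$. The deck group $\Z$ permutes $S$ freely, and we put $\widehat G=W\rtimes\Z$.

\begin{lem}\label{lem:hyp}
The group $\widehat G$ is hyperbolic and has a torsion-free subgroup $G$ of finite index.
\end{lem}

\begin{proof}
The group $\widehat G$ acts on the Cayley graph $\mathcal C$ of $(W,S)$ with finitely many orbits of edges, finite edge stabilizers and infinite cyclic vertex stabilizers. We show that $\mathcal C$ is fine and hyperbolic. Then $\widehat G$ is hyperbolic relative to $\Z$ by Bowditch's definition \cite{Bow}, and hence hyperbolic.

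Consider an embedded cycle of length $l$ through the edge $\{1,s\}$, and let $T$ be the set of its edge labels. Then $T$ spans a connected subcomplex of $L$. Indeed, otherwise $W_T$ would be a free product, and an embedded cycle in its Cayley graph would use the labels of one factor only. So $T$ lies within distance $l$ of $s$ in the locally finite complex $L$, and there are finitely many such cycles. Thus $\mathcal C$ is fine.

The graph $\mathcal C$ is the $1$-skeleton of a $3$-dimensional CAT$(0)$ cube complex. Such a graph is hyperbolic if the sizes of its isometrically embedded square grids are bounded \cite{CDEHV}. Suppose there is a $4\times4$ grid. It gives two families of four hyperplanes, each member of one family crossing each member of the other. No four hyperplanes cross pairwise, so each family contains two disjoint hyperplanes. The reflections in them generate two commuting infinite dihedral groups. These lie in some $W_T$ with $T$ finite. But $W_T$ is hyperbolic by Moussong's theorem \cite[Chapter 12]{Dav08}, since its nerve is flag-no-square. This is a contradiction.

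Finally, map $\widehat G$ to the $\F_2$-vector space spanned by the vertices of $L_0$, sending $\Z$ to $0$ and each $s\in S$ to its image in $L_0$. A nontrivial torsion element of $\widehat G$ lies in $W$ and is conjugate to the product of the vertices of a simplex of $L$. These vertices have distinct images in $L_0$, so the element survives. Let $G$ be the kernel of this map.
\end{proof}

\subsection{Cohomology with compact supports}
Let $P$ be the mapping cylinder of an equivariant cellular map $L'\to\R$, where $L'$ is the barycentric subdivision of $L$. It is a contractible $3$-dimensional complex, properly homotopy equivalent to $\R$. For $s\in S$, let the \emph{mirror} $P_s$ be the closed star of $s$ in $L'\subset P$. For $T\subset S$, put $P^T=\bigcup_{s\in T}P_s$. This union properly deformation retracts onto the full subcomplex of $L$ spanned by $T$. For a cell $c$ of $P$, put $S(c)=\{s:c\subset P_s\}$.

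Let $U$ be the quotient of $W\times P$ in which $(w,x)\sim(ws,x)$ whenever $x\in P_s$. The group $\widehat G$ acts on $U$ properly and cocompactly. For $w\in W$, let $\In(w)$ be the set of $s\in S$ such that $ws$ is shorter than $w$. It is a simplex of $L$, empty only for $w=1$. As in \cite[Chapters 8, 9 and 11]{Dav08}, we build $U$ by adding the chambers $wP$ in order of the length of $w$. Each chamber other than $P$ is attached along the contractible set $wP^{\In(w)}$. So $U$ is contractible.

The next formula is due to Davis \cite{Dav98}. As our chamber is not compact, we include the proof, which follows \cite{DDJO}.

\begin{lem}\label{lem:Davis}
For every coefficient ring $R$,
\[
H^*_c(U;R)\cong\bigoplus_{w\in W}H^*_c\bigl(P,P^{S\setminus\In(w)};R\bigr).
\]
\end{lem}

\begin{proof}
A finitely supported cochain on $U$ is a finitely supported function $f(w,c)$ of an element $w\in W$ and a cell $c$ of $P$, such that $f(\cdot,c)$ is invariant under right multiplication by $W_{S(c)}$. The coboundary acts in the variable $c$ only.

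Let $b_w$ be the characteristic function of the finite coset $wW_{\In(w)}$, whose unique longest element is $w$. Let $T$ be a simplex of $L$, possibly empty. The longest elements of the cosets of $W_T$ are exactly the $w$ with $T\subset\In(w)$, and for these $w$ the function $b_w$ is $W_T$-invariant. By induction on length, these $b_w$ form a basis of the finitely supported $W_T$-invariant functions on $W$.

So each cochain is uniquely a finite sum $\sum_wb_w\otimes f_w$, where $f_w$ is a finitely supported cochain on $P$ supported on the cells $c$ with $S(c)\subset\In(w)$. These are the cells outside $P^{S\setminus\In(w)}$. This decomposition commutes with the coboundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The torsion-free hyperbolic group $G$ of Lemma~\ref{lem:hyp} acts freely and cocompactly on the contractible $3$-dimensional complex $U$. So $G$ is of type FP and $H^*(G;\Z G)=H^*_c(U)$.

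Let $\K$ be a field and let $\sigma$ be a simplex of $L$, possibly empty. The groups $H^*_c(P;\K)=H^*_c(\R;\K)$ are concentrated in degree $1$. By Lemma~\ref{lem:L}, the restriction $H^i_c(P;\K)\to H^i_c(P^{S\setminus\sigma};\K)$ is an isomorphism for $i\le1$. The exact sequence of the pair gives $H^i_c(P,P^{S\setminus\sigma};\K)=0$ for $i\le2$. By Lemma~\ref{lem:Davis},
\[
H^i_c(U;\K)=0\qquad\text{for $i\le2$ and every field $\K$.}
\]
The integral cochain groups are free abelian, so the universal coefficient theorem applies. Taking $\K=\F_p$ for all $p$ shows that $H^i_c(U)$ is torsion-free for $i\le3$. Taking $\K=\Q$ then shows that $H^i_c(U)=0$ for $i\le2$.

The summand of $H^3_c(U)$ corresponding to $w=1$ is $H^3_c(P,L)\cong H^2_c(L)$. By Lemma~\ref{lem:L}, it has $\Z[1/m]$ as a direct summand. So $G$ is a duality group of dimension $3$ with the required dualizing module.
\end{proof}

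\section{Final remarks and comments}\label{s:final}

\begin{rmk}
By the work of Geoghegan and Mihalik \cite{GM} (see \cite[Chapter 13]{Geo}), the group $H^{k+1}(G;\Z G)$ is free abelian modulo torsion exactly when the $k$-th homology of $G$ at infinity is semistable. Every $1$-ended hyperbolic group is semistable in degree $1$ \cite{BM,Swa}. Theorem~\ref{A} shows that semistability fails for some hyperbolic group in each degree $k\ge2$. Theorem~\ref{D} shows that in degree $2$ it can fail even for a duality group. In particular, the boundaries of these groups are not shape equivalent to the boundary of any Coxeter group.
\end{rmk}

\begin{rmk}
Dranishnikov \cite{Dra07} constructed, for a given prime $p$, Markov compacta of dimension $1$ over $\F_p$ and of large rational dimension. He suggested that a Markov compactum might be $p$-singular for only finitely many $p$. The boundary of the group $G_3$ from the introduction is a Markov compactum by \cite{Paw}. Its dimensions over $\Q$ and over $\F_p$ differ for every $p$, so it is $p$-singular for every $p$.
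\end{rmk}

\begin{rmk}
Our results concern cohomology, and they do not identify the homeomorphism types of the boundaries that we construct. For a connected boundary of dimension $2$, the only other reduced cohomology group is the free abelian group $\cH^1$, so Theorem~\ref{A} accounts for all the cohomology up to the rank of $\cH^1$. In higher dimensions we do not control the groups below the top degree. This leaves the following question.
\end{rmk}

\begin{que}
Let $B_2,\dots,B_n$ be stable recursively presented abelian groups. Is there a hyperbolic group $G$ with $\cH^k(\partial G)\cong B_k$ for all $2\le k\le n$ simultaneously?
\end{que}

\begin{thebibliography}{CDEHV08}

\bibitem[BDM83]{BDM} G. Baumslag, E. Dyer and C. F. Miller III, \emph{On the integral homology of finitely presented groups}, Topology 22 (1983), 27--46.

\bibitem[BO08]{BO} I. Belegradek and D. Osin, \emph{Rips construction and Kazhdan property (T)}, Groups Geom. Dyn. 2 (2008), 1--12.

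\bibitem[BM91]{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991), 469--481.

\bibitem[Bie81]{Bie} R. Bieri, \emph{Homological dimension of discrete groups}, 2nd ed., Queen Mary College Mathematical Notes, 1981.

\bibitem[BE73]{BE} R. Bieri and B. Eckmann, \emph{Groups with homological duality generalizing Poincar\'e duality}, Invent. Math. 20 (1973), 103--124.

\bibitem[Bow12]{Bow} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012), 1250016.

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bro82]{Bro} K. S. Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem[CDEHV08]{CDEHV} V. Chepoi, F. Dragan, B. Estellon, M. Habib and Y. Vax\`es, \emph{Diameters, centers, and approximating trees of $\delta$-hyperbolic geodesic spaces and graphs}, Proc. 24th Symposium on Computational Geometry (2008), 59--68.

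\bibitem[Dav98]{Dav98} M. W. Davis, \emph{The cohomology of a Coxeter group with group ring coefficients}, Duke Math. J. 91 (1998), 297--314.

\bibitem[Dav08]{Dav08} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DDJO06]{DDJO} M. W. Davis, J. Dymara, T. Januszkiewicz and B. Okun, \emph{Cohomology of Coxeter groups with group ring coefficients: II}, Algebr. Geom. Topol. 6 (2006), 1289--1318.

\bibitem[DL98]{DL} W. Dicks and I. J. Leary, \emph{On subgroups of Coxeter groups}, in: Geometry and cohomology in group theory, LMS Lecture Note Ser. 252 (1998), 124--160.

\bibitem[Dra99]{Dra99} A. N. Dranishnikov, \emph{Boundaries of Coxeter groups and simplicial complexes with given links}, J. Pure Appl. Algebra 137 (1999), 139--151.

\bibitem[Dra06]{Dra06} A. N. Dranishnikov, \emph{On Bestvina--Mess formula}, Contemp. Math. 394 (2006), 77--85.

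\bibitem[Dra07]{Dra07} A. N. Dranishnikov, \emph{Cohomological dimension of Markov compacta}, Topology Appl. 154 (2007), 1341--1358.

\bibitem[FF26]{FF} F. Fournier-Facio, \emph{Profinite isomorphisms, stable commutator length, and fixed point properties}, arXiv:2603.12095.

\bibitem[FFS26]{FFS} F. Fournier-Facio and R. Sauer, \emph{Kazhdan groups of dimension 16 with prescribed second $\ell^2$-Betti number}, arXiv:2601.00074.

\bibitem[Geo08]{Geo} R. Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.

\bibitem[GM85]{GM} R. Geoghegan and M. L. Mihalik, \emph{Free abelian cohomology of groups and ends of universal covers}, J. Pure Appl. Algebra 36 (1985), 123--137.

\bibitem[GM08]{GrM} D. Groves and J. F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008), 317--429.

\bibitem[Hig61]{Hig} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

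\bibitem[H\'S23]{HS} N. Hoda and J. \'Swi\k atkowski, \emph{Trees of graphs as boundaries of hyperbolic groups}, arXiv:2312.15827.

\bibitem[Kap99]{Kap99} I. Kapovich, \emph{A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. 127 (1999), 461--486.

\bibitem[Kap]{KapP} M. Kapovich, \emph{Problems on boundaries of groups and Kleinian groups}, problem list from the AIM workshop of 2005.

\bibitem[KK00]{KK} M. Kapovich and B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. (4) 33 (2000), 647--669.

\bibitem[Lub96]{Lub} A. Lubotzky, \emph{Free quotients and the first Betti number of some hyperbolic manifolds}, Transform. Groups 1 (1996), 71--82.

\bibitem[LS77]{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Mil76]{Mil} J. J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976), 235--247.

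\bibitem[Ols93]{Ols} A. Yu. Ol'shanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993), 365--409.

\bibitem[Osi06]{Osi06} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006), no. 843.

\bibitem[Osi07]{Osi07} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007), 295--326.

\bibitem[Paw15]{Paw} D. Pawlik, \emph{Gromov boundaries as Markov compacta}, preprint, 2015.

\bibitem[PS24]{PS} N. Petrosyan and B. Sun, \emph{Cohomology of group theoretic Dehn fillings II}, Adv. Math. 437 (2024), 109412.

\bibitem[P\'S09]{PrS} P. Przytycki and J. \'Swi\k atkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension 3}, Groups Geom. Dyn. 3 (2009), 453--468.

\bibitem[Rip82]{Rip} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982), 45--47.

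\bibitem[Sun20]{Sun} B. Sun, \emph{Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems}, J. Algebra 542 (2020), 277--307.

\bibitem[Swa96]{Swa} G. A. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996), 98--100.

\bibitem[\'Swi16]{Swi16} J. \'Swi\k atkowski, \emph{The dense amalgam of metric compacta and topological characterization of boundaries of free products of groups}, Groups Geom. Dyn. 10 (2016), 407--471.

\end{thebibliography}
\end{document}
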